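\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\La}{\Lambda}
\newcommand{\Dt}{\Delta}
\newcommand{\Gm}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\pp}{\boxtimes}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Fix}{\operatorname{Fix}}
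\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[A formula for local terms]{A formula for the local terms of a quasi-finite correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the local terms in the Lefschetz--Verdier trace formula for every quasi-finite correspondence and every constructible complex, in all dimensions and characteristics. Each true local term is an integral of naive local terms against a $\ZZ[1/p]$-valued measure. This measure depends neither on the sheaf nor on $\ell$, and is given by intersection numbers. No twist by Frobenius, transversality or tameness is required.
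\end{abstract}
\maketitle

\section*{Introduction}

Let $X\overset{c_1}{\longleftarrow}C\overset{c_2}{\longrightarrow}X$ be a correspondence over an algebraically closed field $k$ of characteristic exponent $p$, let $\F$ be a constructible $\ell$-adic complex on $X$, and let $u:c_{2!}c_1^*\F\to\F$ be a morphism. Every proper connected component $\beta$ of the scheme of fixed points carries a \emph{true local term} $LT_\beta(u)$. For proper $X$ and $C$, the Lefschetz--Verdier formula \cite{Il1} states that these terms add up to the trace of $u$ on the cohomology. They are defined by duality on $X\times X$, and the definition does not tell how to compute them.

When $c_2$ is quasi-finite, a fixed point $y$ also carries a \emph{naive local term} $\Tr(u_y)$, the trace on a stalk. The problem of expressing true local terms through naive ones goes back to SGA5, where it is treated for curves \cite{Il2}. In higher dimensions the two are known to be equal after a twist by a high power of Frobenius (Deligne's conjecture, see \cite{Pi,Fu,Va1}), for contracting correspondences \cite{Fu,Va2}, and at transversal fixed points \cite{Va4}. In general they differ, because of multiplicities and of wild ramification.

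Kato--Saito \cite{KS} and Abbes--Saito \cite{AS} computed traces by logarithmic intersection numbers, for tame sheaves and for correspondences which preserve a normal crossings boundary and do not expand it. Local terms of motivic origin are known to come from zero-cycles \cite{Ol,Ji}. To our knowledge there was no general formula, even for an isolated fixed point of a self-map of a smooth surface.

This paper gives such a formula. To state it, we enlarge the set of fixed points. A \emph{twisted fixed point} is a geometric point $y$ of $C$, not necessarily closed, together with an isomorphism $\gamma$ between $c_1(y)$ and $c_2(y)$ as points of the \'etale topos of $X$. It has a naive local term $\tau_u(y,\gamma)=\Tr(\gamma^{-1}\circ u_y)$. We show that the set $\Si$ of twisted fixed points carries a unique finitely additive $\ZZ[1/p]$-valued measure $\mu_\beta$ such that
\[
LT_\beta(u)=\int_\Si\tau_u\,d\mu_\beta
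\]
for all $\ell$, $\F$ and $u$, and we express $\mu_\beta$ through intersection numbers on alterations. For torsion coefficients the integral is a finite sum. For $\ell$-adic coefficients it is a limit of finite sums.

The formula also holds for local terms at infinity, in the setting of \cite{Va1}. Hence we get a trace formula for non-proper schemes over any algebraically closed field, without a twist. Over $\ov{\mathbb F}_q$ we deduce that the naive local terms of high Frobenius twists of $u$ determine each true local term of $u$ itself.

The proof has three steps. We split the local term into contributions of strata on which $\F$ is lisse, reduce each contribution to the constant sheaf on an alteration, and compute the local terms of the constant sheaf.

Two of the ingredients appear to be new. The first concerns the splitting. Traces are additive along \emph{invariant} subsets, but a correspondence usually preserves no stratification adapted to $\F$. We factor the trace through a group $H(c)$, and prove that this group splits along \emph{every} stratification. The geometric reason is that $c_2(y)$ is never a proper specialization of $c_1(y)$. The second is a formula for the constant sheaf, involving determinants of boundary multiplicities, which remains valid when the boundary is expanded.

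Several ideas come from earlier work. The group $H(c)$ is modelled on the categorical trace of \cite{GV,AGKRRV}. The measure is an algebraic version of the Nielsen--Reidemeister trace, and extends the non-commutative traces of \cite{Il2}. The measurable sets resemble the twisted Galois stratifications of \cite{To}. The passage to an alteration follows \cite{KS}, and relies on a blow-up constructed in \cite{Va3}.

\section*{Notation and conventions}

Schemes are separated and of finite type over an algebraically closed field $k$ of characteristic exponent $p$. Points need not be closed. We fix an algebraically closed geometric point above each point, and use it to form stalks.

The letter $\ell$ denotes a prime invertible in $k$. The coefficient ring $\La$ is a finite commutative $\ZZ_\ell$-algebra, a finite extension of $\QQ_\ell$, or the ring of integers of such an extension. We write $D^b_{ctf}(X,\La)$ for the category of constructible complexes of finite tor-dimension, $K_X$ for the dualizing complex, $\DD$ for Verdier duality, and $\Dt$ for the diagonal map. For finite $\La$, we denote by $D(X)$ the unbounded derived category of \'etale sheaves of $\La$-modules. Functors are derived.

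Let $V$ be smooth of dimension $d$. For a morphism $c:C\to V\times V$, the group $\Hom(c_{2!}\La,\La)=H^{-2d}(C,K_C(-d))$ receives the cycle class map from $CH_d(C)$. Cycle classes commute with proper push-forwards. The class of a smooth scheme commutes with refined pull-backs \cite[6.6]{Ful} along morphisms of smooth schemes (apply \cite[Lem. 2.1.2]{KS} to graphs).

For a strict normal crossings divisor $D=\bigcup_{i\in I}D_i$ on $V$ and $J\subset I$, we put $D_J=\bigcap_{i\in J}D_i$, with $D_\emptyset=V$.

\section{Formulation of the result}

\subsection{Preliminaries on correspondences}

\begin{Emp}\label{E:corr}
{\bf Invariant subsets.}
Let $c=(c_1,c_2):C\to X\times X$ be a correspondence. A \emph{$c$-morphism} is a map $u:c_{2!}c_1^*\F\to\F$ with $\F\in D^b_{ctf}(X,\La)$. For a locally closed $S\subset X$, put $C_S=c^{-1}(S\times S)$, and let $c|_S:C_S\to S\times S$ be the restriction of $c$.

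A closed subset $Z\subset X$ is \emph{invariant} if $c_2^{-1}(Z)\subset c_1^{-1}(Z)$ as sets. If $S$ is open, or closed and invariant, then $u$ restricts to a $c|_S$-morphism $u|_S$ (see \cite[1.1.3]{Va1}).

We call $Z$ \emph{locally invariant} if each of its points has an open neighborhood $X'$ such that $Z\cap X'$ is invariant for $c|_{X'}$. In this case the open set
\[
C^+=C\sm\ov{c_2^{-1}(Z)\sm c_1^{-1}(Z)}
\]
contains $\Fix(c):=c^{-1}(\Dt(X))$, and $Z$ is invariant for the restriction of $c$ to $C^+$ (see \cite[Lem. 2.3.2]{Va1}).
\end{Emp}

\begin{Emp}\label{E:LT}
{\bf True local terms.}
A $c$-morphism $u$ is the same as a map $c_!\La\to\DD\F\pp\F$. Composing it with the evaluation map $\DD\F\pp\F\to\Dt_*K_X$, we get an element of
\[
\Hom(c_!\La,\Dt_*K_X)=H^0(\Fix(c),K_{\Fix(c)}).
\]
If $\beta\subset\Fix(c)$ is open and proper over $k$, the integral of this element over $\beta$ is the \emph{local term} $LT_\beta(u)\in\La$ (see \cite[2.2.1]{Va1}).
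\end{Emp}

In the rest of this subsection, $c_2$ is quasi-finite.

\begin{Emp}\label{E:twisted}
{\bf Twisted fixed points.}
For $y\in C$, the stalk $\F_{c_1(y)}$ is a direct summand of the stalk of $c_{2!}c_1^*\F$ at $c_2(y)$. Thus $u$ induces a map $u_y:\F_{c_1(y)}\to\F_{c_2(y)}$.

A \emph{twisted fixed point} is a pair $(y,\gamma)$, where $y\in C$ and $\gamma$ is an isomorphism from the functor $\G\mapsto\G_{c_1(y)}$ to the functor $\G\mapsto\G_{c_2(y)}$ on \'etale sheaves of sets on $X$. Such a $\gamma$ exists if and only if $c_1(y)$ and $c_2(y)$ are the same point $x$ of the scheme $X$. The possible $\gamma$ then form a torsor under the absolute Galois group of $k(x)$, and we say that $(y,\gamma)$ \emph{lies over} $x$.

Let $\Si(c)$ be the set of twisted fixed points. Those lying over closed points are the closed points of $\Fix(c)$. The \emph{naive local terms} of $u$ form the function
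\[
\tau_u:\Si(c)\to\La,\qquad \tau_u(y,\gamma)=\Tr(\gamma^{-1}\circ u_y).
\]
\end{Emp}

\begin{Emp}\label{E:chart}
{\bf Charts and cells.}
a) A \emph{chart} $(S,Y)$ consists of a smooth irreducible locally closed subscheme $S\subset X$ and a connected finite \'etale Galois cover $Y\to S$, with group $G$, such that

(i) $S$ is closed and $c|_{X'}$-invariant in some open $X'\subset X$;

(ii) $(C_S)_{red}$ is smooth, and $c_2:C_S\to S$ is a universal homeomorphism followed by an \'etale morphism;

(iii) $c_1$ maps every irreducible component of $C_S$ dominantly to $S$.

\noindent The restriction of a chart to a dense open subset of $S$ is again a chart.

b) The finite \'etale cover $\rho:Y^{(2)}:=(Y\times Y)/G\to S\times S$ classifies the $G$-equivariant bijections $Y_{s_1}\to Y_{s_2}$ between fibers. Put $C^Y=C_S\times_{S\times S}Y^{(2)}$. A \emph{cell} is a connected component $A$ of $(C^Y)_{red}$. It is smooth of dimension $\dim S$.

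A twisted fixed point $(y,\gamma)$ lying over $S$ gives a bijection $\gamma:Y_{c_1(y)}\to Y_{c_2(y)}$, hence a point of $C^Y$. Let $\Si_A\subset\Si(c)$ consist of the pairs for which this point lies in $A$.

c) For finite $\La$, the chart is \emph{adapted} to $\F$ if $\F|_S$ is isomorphic to the complex attached to $Y$ and to a bounded complex of $\La[G]$-modules which are finitely generated and projective over $\La$.
\end{Emp}

The following lemma is proved in \ref{E:proofcharts} and \ref{L:lisse}.

\begin{Lem}\label{L:charts}
a) The sets $\Si_A$ are non-empty.

b) Let finitely many charts $(S_t,Y_t)$ and, for finite $\La$, finitely many complexes be given. Then $X$ has a finite partition into charts $(S,Y)$, adapted to these complexes, such that for each $t$ either $S\cap S_t=\emptyset$, or $S\subset S_t$ and $Y$ trivializes $Y_t$. For every cell $B$ of this partition and every cell $A$ of $(S_t,Y_t)$, the set $\Si_B$ is contained in $\Si_A$ or is disjoint from it.

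c) If a chart is adapted to $\F$, then $\tau_u$ takes a constant value $\tau_u(A)$ on $\Si_A$ for each of its cells $A$.
\end{Lem}

\begin{Def}
A subset of $\Si(c)$ is \emph{constructible} if it is a finite union of sets $\Si_A$, for cells $A$ of various charts. By Lemma \ref{L:charts} these subsets form a Boolean algebra. A \emph{measure} is a finitely additive function $\mu$ on this algebra with values in $\ZZ[1/p]$.

For finite $\La$ we put $\int\tau_u\,d\mu=\sum_A\mu(\Si_A)\tau_u(A)$, where $A$ runs over the cells of a partition adapted to $\F$. For a ring of integers we take the limit of these sums modulo the powers of $\ell$. For its fraction field we extend by linearity.
\end{Def}

\subsection{Indices and models}

\begin{Def}\label{D:index}
Let $V$ be smooth and connected of dimension $d$, and let $D=\bigcup_{i\in I}D_i$ be a strict normal crossings divisor on $V$.

a) A correspondence $b:W\to V\times V$ is \emph{logarithmic} if $W$ is smooth and connected of dimension $d$, the set $E=b_1^{-1}(D)$ is a strict normal crossings divisor $\bigcup_{a\in I'}E_a$, and $b_2^{-1}(D)\subset E$.

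b) Let $m_{a,i}$ be the multiplicity of $E_a$ in $b_2^*D_i$. Choose a map $\iota:I'\to I$ such that $b_1(E_a)\subset D_{\iota(a)}$. For $J'\subset I'$ put
\[
\delta(J')=\det\big(m_{a,\iota(a')}\big)_{a,a'\in J'},\qquad \delta(\emptyset)=1.
\]
If $\delta(J')\neq0$, then $\iota$ is injective on $J'$, and $b$ maps $E_{J'}$ into $D_J\times D_J$, where $J=\iota(J')$. Pulling $[E_{J'}]$ back by the diagonal of $D_J$, we get a zero-cycle class on $E_{J'}\cap\Fix(b)$. For $\beta\subset\Fix(b)$ open and proper over $k$, let $(E_{J'}\cdot\Dt)_\beta$ be the degree of the part of this class which lies on $\beta$. The \emph{index} of $b$ at $\beta$ is the integer
\begin{equation}\label{Eq:index}
\Ind_\beta(b)=\sum_{J'\subset I',\ \delta(J')\neq0}(-1)^{|J'|}\,\delta(J')\,(E_{J'}\cdot\Dt)_\beta .
\end{equation}
\end{Def}

\begin{Emp}\label{E:model}
{\bf Models of cells.}
Let $c$ be a correspondence, and let $U\subset X$ be an open subset such that $c_2$ is quasi-finite on $C_U$. Let $A$ be a cell of a chart $(S,Y)$ for $c|_U$, and put $d=\dim S$. Let $\Gm\subset C_S$ be the image of $A$, and let $\ov S\subset X$ and $\ov\Gm\subset C$ be the closures.

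a) A \emph{model} of $A$ is an alteration $\varphi:V\to\ov S$, with a lifting $V^0:=\varphi^{-1}(S)\to Y$, such that $V$ is smooth, $D=V\sm V^0$ is a strict normal crossings divisor, and $D$ is locally invariant for the correspondence
\[
c_V:C_V:=\ov\Gm\times_{X\times X}(V\times V)\to V\times V.
\]
We denote by $N$ the degree of $\varphi$, and by $e$ the inseparable degree of $c_2:A\to S$.

b) Put $C_V^0=c_V^{-1}(V^0\times V^0)$. It is contained in the open set $C_V^+$ attached to $D$ in \ref{E:corr}. The lifting gives a morphism of smooth schemes $g:V^0\times V^0\to Y^{(2)}$, hence a class $g^![A]\in CH_d(C_V^0)$. Represent it by a cycle, and apply de Jong's theorem \cite[Thm. 4.1]{dJ} to the closures in $C_V^+$ of its components. We get an expression
\begin{equation}\label{Eq:cycle}
g^![A]=\sum_s r_s\,h_{s*}[W_s^0]\quad\text{in }CH_d(C_V^0)\otimes\QQ .
\end{equation}
Here $r_s\in\QQ$, each $h_s:W_s\to C_V^+$ is proper, $b_s=c_V\circ h_s$ is logarithmic, and $W_s^0=h_s^{-1}(C_V^0)$.
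\end{Emp}

\subsection{Main theorem}

\begin{Thm}\label{T:main}
Let $c:C\to X\times X$ be a correspondence. Let $U\subset X$ be an open subset such that $c_2$ is quasi-finite on $C_U$ and $X\sm U$ is locally invariant. Let $\beta\subset\Fix(c)$ be open and proper over $k$. Then there is a measure $\mu_\beta$ on $\Si(c|_U)$ with the following properties.

a) For all $\ell$ and $\La$, every $\F\in D^b_{ctf}(X,\La)$ which vanishes outside $U$, and every $c$-morphism $u:c_{2!}c_1^*\F\to\F$, we have
\begin{equation}\label{Eq:main}
LT_\beta(u)=\int_{\Si(c|_U)}\tau_u\,d\mu_\beta .
\end{equation}

b) Every constructible set is a finite disjoint union of sets $\Si_A$ such that $A$ has a model. For every such $A$, every model and every expression \eqref{Eq:cycle}, we have
\begin{equation}\label{Eq:measure}
\mu_\beta(\Si_A)=\frac1{eN}\sum_s r_s\Ind_{\beta_s}(b_s),
\end{equation}
where $\beta_s$ is the preimage of $\beta$ in $\Fix(b_s)$.

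c) If $X\sm U$ is invariant, for instance empty, then $\mu_\beta$ is the only measure satisfying a).
\end{Thm}

If $c_1$ is proper over $U$, then $u$ induces an endomorphism $R\Gm_c(u)$ of $R\Gm_c(X,\F)$ (see \cite[1.1.4]{Va1}).

\begin{Cor}\label{C:global}
Let $c$ and $U$ be as in Theorem \ref{T:main}, and assume that $c_1^{-1}(U)\to U$ is proper. Then there is a measure $\mu$, given by \eqref{Eq:measure} for a compactification of $c$, such that for all $\ell,\La,\F,u$ as in a) we have
\[
\Tr(R\Gm_c(u))=\int_{\Si(c|_U)}\tau_u\,d\mu .
\]
\end{Cor}

Suppose now that $k=\ov{\mathbb F}_q$, and that $c$, $U$ and $\F$ are defined over $\fq$. Put $c^{(n)}=(\Fr^n\circ c_1,c_2)$. The canonical isomorphism $\Fr^{n*}\F\cong\F$ turns a $c$-morphism $u$ into a $c^{(n)}$-morphism $u^{(n)}$.

\begin{Cor}\label{C:frob}
In the situation of Theorem \ref{T:main}, let $c$, $U$, $\F$ and $\F'$ be defined over $\fq$, and let $\F$ and $\F'$ vanish outside $U$.

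a) Let $\La$ be finite. For every sufficiently large and divisible $n$, there are closed points $y_t\in\Fix(c^{(n)}|_U)$ and numbers $m_t\in\ZZ[1/p]$ such that
\[
LT_\beta(u)=\sum_t m_t\Tr(u^{(n)}_{y_t})
\]
for every $c$-morphism $u$ of $\F$ or of $\F'$.

b) Let $\La$ be arbitrary, and let $u$ and $u'$ be $c$-morphisms of $\F$ and $\F'$. If $\Tr(u_y^{(n)})=\Tr(u'^{(n)}_y)$ for all large $n$ and all closed $y\in\Fix(c^{(n)}|_U)$, then $LT_\beta(u)=LT_\beta(u')$.
\end{Cor}

\begin{Emp}
{\bf Examples.}
a) By \eqref{Eq:measure}, a closed point of $\Fix(c|_U)$ has measure $1$ if it lies in $\beta$, and measure $0$ otherwise. So at an isolated fixed point $y$, the difference $LT_y(u)-\Tr(u_y)$ is the integral of $\tau_u$ over the non-closed twisted fixed points. By Theorem \ref{T:main} c), the equalities of true and naive local terms in \cite{Fu,Va1,Va4} say that $\mu_y$ is a Dirac measure in those cases.

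b) Let $X$ be a smooth curve, let $c=(f,\Id)$ for a non-constant $f\neq\Id$, and let $x$ be a fixed point. Choose a chart $(S,Y)$ adapted to $\F$ with $S\subset X\sm\{x\}$ open. The normalization $V$ of $X$ in $Y$ is a model of each cell, and we get
\[
LT_x(u)=\Tr(u_x)+\frac1{|G|}\sum_A\tau_u(A)\sum_z\ord_z(1-t_1/t_2),
\]
where the coefficient of each $\tau_u(A)$ is computed in $\ZZ[1/p]$. Here $z$ runs over the branches of the closure of $g^{-1}(A)$ at points $(v,v)$ with $v$ above $x$, and $t_1,t_2$ are the two pull-backs of a uniformizer at $v$ (compare \cite{Il2}).

For $f(s)=s+1$ on $\mathbb P^1$, the point $x=\infty$ and the cover $t^p-t=s$ in characteristic $p$, there are $p$ cells, each of measure $1/p$. Thus the denominators cannot be avoided.

c) Let $V=W=\mathbb A^2$, let $D$ be the union of the axes, and put $b_1=\Id$ and $b_2(x,y)=(xy,xy^2)$. The index at the origin is $1-(1+2)+1=-1$. The intersection number with the logarithmic diagonal over the origin is $0$. So the formula of \cite{KS,AS} does not extend as it stands to expanding correspondences.
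\end{Emp}

\begin{Rem}
Since $\mu_\beta$ does not depend on $\ell$, neither does $LT_\beta(u)$ whenever $\tau_u$ is given by one function with constructible level sets and finitely many algebraic values. We do not prove that local terms are independent of $\ell$ for arbitrary compatible systems with infinite monodromy.
\end{Rem}

\section{Proof of the Main Theorem}

From now on $\La$ is finite, unless we say otherwise.

\subsection{The trace group}

\begin{Emp}\label{E:P}
{\bf External products.}
Let $\PP(X\times X')$ be the smallest full triangulated subcategory of $D(X\times X')$ which is closed under direct sums and contains all $\F\pp\F'$ with $\F$ and $\F'$ in $D^b_{ctf}$. By Brown representability \cite[Thm. 4.1]{Ne}, its inclusion has a right adjoint $\Pi$.

By the K\"unneth formulas (\cite[1.6, 1.7]{Il1} and \cite[Th. finitude]{De}), the functors $(f\times f')^*$, $(f\times f')_!$, $(f\times f')_*$ and $(f\times f')^!$ act on external products factor by factor. They commute with direct sums, so they preserve $\PP$. Passing to right adjoints, we see that $\Pi$ commutes with $(f\times f')_*$ and with $(f\times f')^!$.

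Put $\K_X=\Pi(\Dt_*K_X)$. Every map $P\to\Dt_*K_X$ with $P\in\PP(X\times X)$ lifts uniquely to $\K_X$.
\end{Emp}

\begin{Lem}\label{L:K}
For locally closed embeddings $a:S\to X$ and $a':S'\to X$, the complex $(a\times a')^!\K_X$ is the direct image of $\K_{S\cap S'}$ in $S\times S'$.
\end{Lem}

\begin{proof}
By base change, $(a\times a')^!\Dt_*K_X$ is the direct image of $\Dt_*K_{S\cap S'}$. Now apply $\Pi$.
\end{proof}

\begin{Emp}\label{E:H}
{\bf The group $H(c)$.}
For any correspondence $c$, put
\[
H(c)=\Hom(c_!\La,\K_X)=H^0(C,c^!\K_X).
\]

a) The map $\K_X\to\Dt_*K_X$ defines a functional $LT_\beta:H(c)\to\La$. The evaluation map of $\F$ lifts to $\varepsilon_\F:\DD\F\pp\F\to\K_X$. Hence a $c$-morphism $u$ has a class $[u]\in H(c)$, and $LT_\beta([u])=LT_\beta(u)$.

b) Classes restrict to open subsets of $C$ and, by Lemma \ref{L:K}, to open subsets of $X$. This is compatible with $u\mapsto[u]$. The value $LT_\beta(w)$ depends only on the restriction of $w$ to a neighborhood of $\beta$.

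c) Let $b:B\to V\times V$ be a correspondence, and let $\varphi:V\to X$ and $h:B\to C$ be proper maps with $c\circ h=(\varphi\times\varphi)\circ b$. The map $\varphi_*K_V\to K_X$ induces a map $(\varphi\times\varphi)_*\K_V\to\K_X$. Together with
\[
c_!\La\to c_!h_*\La=(\varphi\times\varphi)_*b_!\La
\]
it defines a push-forward $\varphi_*:H(b)\to H(c)$, which we also denote by $h_*$ when $\varphi=\Id$. It is compatible with composition and with restriction to open subsets. It lies over the proper push-forward $H^0(\Fix(b),K)\to H^0(\Fix(c),K)$. Therefore $LT_\beta(\varphi_*w)=LT_{\beta'}(w)$, where $\beta'\subset\Fix(b)$ is the preimage of $\beta$.
\end{Emp}

\begin{Emp}\label{E:vanish}
{\bf Vanishing on a closed subset.}
For a closed embedding $i:Z\to X$, put $\Theta_Z=(1\times i)_*(1\times i)^*$. We say that $w\in H(c)$ \emph{vanishes on $Z$} if its image in $\Hom(c_!\La,\Theta_Z\K_X)$ is zero. This notion has the following properties.

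a) It passes to closed subsets of $Z$, and is preserved by restriction to open subsets of $C$ or of $X$.

b) In the situation of \ref{E:H} c), if $w$ vanishes on $\varphi^{-1}(Z)$, then $\varphi_*w$ vanishes on $Z$. This follows from proper base change.

c) If $\F|_Z=0$, then $[u]$ vanishes on $Z$, because $\Theta_Z(\DD\F\pp\F)=0$.
\end{Emp}

\begin{Emp}\label{E:rings}
{\bf Change of coefficients.}
Extension of scalars along $\La\to\La'$ preserves external products and dualizing complexes. So it gives a map $\K_{X,\La}\otimes_\La\La'\to\K_{X,\La'}$, and hence a map between the groups $H(c)$. This map commutes with the constructions of \ref{E:H} and preserves vanishing on $Z$.
\end{Emp}

\subsection{Restriction to arbitrary strata}

\begin{Emp}\label{E:weak}
{\bf Weakly invariant subsets.}
We call a closed subset $Z\subset X$ \emph{weakly invariant} if there is no $y\in C$ with $c_1(y)\notin Z$ and $c_2(y)\in Z\cap\ov{\{c_1(y)\}}$.

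a) A locally invariant subset is weakly invariant. Indeed, for such a $y$ every neighborhood of $c_2(y)$ would contain $c_1(y)$.

b) If $c_2$ is quasi-finite, then
\[
\dim\ov{\{c_1(y)\}}\leq\dim\ov{\{y\}}=\dim\ov{\{c_2(y)\}}.
\]
So $c_2(y)\in\ov{\{c_1(y)\}}$ forces $c_2(y)=c_1(y)$. Hence \emph{every} closed subset is weakly invariant.
\end{Emp}

The next theorem is the key to the argument. It is proved in Section \ref{S:split}.

\begin{Thm}\label{T:split}
Let $c$ be any correspondence, $i:Z\to X$ a weakly invariant closed subset, and $j:U\to X$ its complement.

a) Every $w\in H(c|_U)$ is the restriction of a unique class $j_!w\in H(c)$ which vanishes on $Z$.

b) For every $w\in H(c)$ there is a unique $i^*w\in H(c|_Z)$ such that $w-i_*i^*w$ vanishes on $Z$. We have $w=j_!(w|_U)+i_*i^*w$.

c) If $Z$ is invariant, then $i^*[u]=[u|_Z]$ for every $c$-morphism $u$.
\end{Thm}

\begin{Cor}\label{C:strata}
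Let $c_2$ be quasi-finite. For a locally closed $S\subset X$, choose a closed embedding $i:S\to X'$ into an open subset $j:X'\to X$, and put
\[
\res_S(w)=i^*(w|_{X'})\in H(c|_S),\qquad \ext_S=j_!i_*:H(c|_S)\to H(c).
\]
These maps do not depend on $X'$, and are transitive for $S\subset T\subset X$. For every finite partition of $X$ into locally closed subsets $S$, we have
\[
w=\sum_S\ext_S\res_S(w).
\]
\end{Cor}

\begin{proof}
The characterization of $i^*$ shows that it commutes with restriction to open subsets. It is also transitive. Indeed, for closed subsets $i':Z'\to Z$ and $i:Z\to X$, the classes $w-i_*i^*w$ and $i_*(i^*w-i'_*i'^*i^*w)$ vanish on $Z'$ by \ref{E:vanish}, hence so does their sum. Thus $\res_S$ is independent of $X'$ and transitive.

A class is determined by its restrictions to the parts of a finite partition. To see this, refine the partition and order it so that each part is open in the complement of the preceding ones, and apply Theorem \ref{T:split} b) repeatedly.

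The class $\ext_Sw$ restricts to $w$ on $S$, and to zero on $X'\sm S$ and on $X\sm X'$. So it restricts to zero on every locally closed subset disjoint from $S$. These properties determine it. Hence $\ext_S$ is independent of $X'$ and transitive. Finally, the two sides of the asserted equality have the same restriction to each $S$.
\end{proof}

\subsection{Classes of cells}

In this subsection $c_2$ is quasi-finite.

\begin{Emp}\label{E:proofcharts}
{\bf Proof of Lemma \ref{L:charts} a) and b).}
a) The generic point of $A$ lies over a point $y$ such that $c_1(y)$ and $c_2(y)$ both equal the generic point $\eta$ of $S$. The Galois group of $k(\eta)$ maps onto $G$, since $Y$ is connected. So every equivariant bijection $Y_{c_1(y)}\to Y_{c_2(y)}$ is induced by some $\gamma$.

b) By noetherian induction, it suffices to find one chart of the required kind with $S$ open in a given non-empty closed subset $Z$. Let $\eta$ be a generic point of $Z$, and let $y$ be a generic point of $c_2^{-1}(\ov{\{\eta\}})$. If $c_2(y)\neq\eta$, then $\eta\notin\ov{\{c_2(y)\}}$. If $c_2(y)=\eta\neq c_1(y)$, then $\eta\notin\ov{\{c_1(y)\}}$ by \ref{E:weak} b). Remove from $X$ these closures and the other components of $Z$. We get an open set $X'\ni\eta$ such that $S=Z\cap X'$ satisfies (i) and (iii) of \ref{E:chart}.

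These conditions survive shrinking $S$. After shrinking, $S$ is smooth, satisfies (ii), and is contained in or disjoint from each $S_t$. Represent the given complexes by bounded complexes of flat constructible sheaves \cite[Rapport, 4.6]{De}. These sheaves are locally constant on a small enough $S$. Choose $Y$ which trivializes them and the covers $Y_t$.

If $S\subset S_t$, then $Y_t|_S$ is induced from $Y$ by a homomorphism of Galois groups. This gives a map $C^Y\to C^{Y_t}$, compatible with twisted fixed points, and the last assertion follows.
\end{Emp}

\begin{Emp}\label{E:cellclass}
{\bf Construction.}
Let $(S,Y)$ be a chart of dimension $d$. Put $P_Y=\rho_*\La(d)[2d]\in D(S\times S)$. The $\La[G\times G]$-module corresponding to $\rho_*\La$ has a left resolution by finite free modules, and these correspond to external products. A complex bounded above is the homotopy colimit of its stupid truncations, so $P_Y\in\PP(S\times S)$.

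Evaluation at the identity section of $Y^{(2)}$ over the diagonal gives a map $\Dt^*P_Y\to\La(d)[2d]=K_S$, hence a map $\varepsilon_Y:P_Y\to\K_S$.

By condition (ii), we have $c_2^!=c_2^*$ for $c_2:C_S\to S$, the counit being summation over the fibers. Since $\La(d)[2d]=\mathrm{pr}_2^!\La$ on $S\times S$, we get
\begin{equation}\label{Eq:PY}
\Hom((c|_S)_!\La,P_Y)=H^0(C_S,c^*\rho_*\La)=H^0(C^Y,\La).
\end{equation}
For a cell $A$, let $\langle A\rangle\in H(c|_S)$ be the image under $\varepsilon_Y$ of the characteristic function $1_A$. These classes are compatible with change of coefficients.
\end{Emp}

\begin{Lem}\label{L:lisse}
Let $(S,Y)$ be a chart adapted to $\F$, and let $u$ be a $c|_S$-morphism of $\F|_S$. Then $\tau_u$ is constant on each $\Si_A$, and $[u]=\sum_A\tau_u(A)\langle A\rangle$.
\end{Lem}

\begin{proof}
On $S\times S$ we have $\DD\F\pp\F=\mathcal H(d)[2d]$, where $\mathcal H=\mathcal Hom(\mathrm{pr}_1^*\F,\mathrm{pr}_2^*\F)$. On $Y^{(2)}$ there is a tautological isomorphism of complexes $a:\mathrm{pr}_1^*\F\to\mathrm{pr}_2^*\F$. The rule $v\mapsto\Tr(a^{-1}\circ v)$ defines a map $\rho^*\mathcal H\to\La$, and so a map $\mathrm{tr}:\DD\F\pp\F\to P_Y$. Over the identity section it is the evaluation map. Hence $\varepsilon_\F=\varepsilon_Y\circ\mathrm{tr}$.

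By \eqref{Eq:PY}, $\mathrm{tr}\circ u$ is a locally constant function on $C^Y$. Its value at a point $a$ above $y$ is $\Tr(a^{-1}\circ u_y)$. If $a$ comes from $(y,\gamma)$, this value is $\tau_u(y,\gamma)$.
\end{proof}

Lemma \ref{L:charts} c) follows, because by condition (i) every $c$-morphism restricts to $S$, with the same naive local terms there.

\begin{Prop}\label{P:decomp}
Let $T\subset X$ be locally closed, and let $u$ be a $c|_T$-morphism of $\F\in D^b_{ctf}(T,\La)$. For every finite partition of $T$ into charts $(S,Y)$ adapted to $\F$, we have
\[
\ext_T[u]=\sum_{(S,Y)}\sum_A\tau_u(A)\,\ext_S\langle A\rangle\quad\text{in }H(c).
\]
\end{Prop}

\begin{proof}
Each $S$ is closed and invariant in an open subset of $T$. So $\res_S[u]=[u|_S]$ by Theorem \ref{T:split} c). Now apply Corollary \ref{C:strata} to $c|_T$, and use Lemma \ref{L:lisse} and the transitivity of $\ext$.
\end{proof}

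\begin{Emp}\label{E:test}
{\bf Example.}
Let $A$ be a cell of $(S,Y)$, and let $\mathcal L_Y$ be the direct image of $\La$ under $Y\to S$. Define a $c|_S$-morphism $u_A:c_1^*\mathcal L_Y\to c_2^*\mathcal L_Y$ by letting $(u_A)_y$ be the sum of the isomorphisms given by the geometric points of $A$ above $y$. A non-trivial automorphism of a $G$-torsor has no fixed points. Therefore $\tau_{u_A}=|G|\cdot1_{\Si_A}$, and $[u_A]=|G|\langle A\rangle$.
\end{Emp}

\subsection{The constant sheaf}

Let $b:W\to V\times V$ be logarithmic. Put $W^0=W\sm E$, and let $j:V^0=V\sm D\to V$ be the inclusion. Then $b_1^*j_!\La$ is the extension by zero of $\La_{W^0}$, so
\[
\Hom(b_{2!}b_1^*j_!\La,j_!\La)=H^0(W^0,b_2^!\La).
\]
Let $u_b$ be the $b$-morphism given by the cycle $[W^0]$. The following result is proved in Section \ref{S:index}.

\begin{Thm}\label{T:index}
For every $\beta\subset\Fix(b)$, open and proper over $k$, we have $LT_\beta(u_b)=\Ind_\beta(b)$ in $\La$.
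\end{Thm}

\subsection{Proof of Theorem \ref{T:main}}

Charts and the maps $\ext_S$ now refer to $c|_U$. By \ref{E:weak} a) and Theorem \ref{T:split} a), we have a functional
\[
\lambda=LT_\beta\circ j_!:H(c|_U)\to\La .
\]

\begin{Emp}\label{E:measure}
{\bf Construction of the measure.}
Fix $\ell$. For a cell $A$, the elements $\lambda(\ext_S\langle A\rangle)\in\ZZ/\ell^r$ are compatible as $r$ varies, by \ref{E:rings}. They define an element $\mu^\ell(A)\in\ZZ_\ell$.

Let $A_t$ be finitely many cells of charts $(S_t,Y_t)$ with groups $G_t$. Choose a partition of $U$ as in Lemma \ref{L:charts} b). Its charts inside $S_t$ are adapted to $\mathcal L_{Y_t}$ for all $r$. Apply Proposition \ref{P:decomp} to $u_{A_t}$, then apply $\lambda$, and let $r$ grow. We get an equality in $\ZZ_\ell$, which after division by $|G_t|$ reads
\[
\mu^\ell(A_t)=\sum_{\Si_B\subset\Si_{A_t}}\mu^\ell(B).
\]
Here $B$ runs over the cells of the partition. The sets $\Si_B$ are disjoint and non-empty. Hence every linear relation between the functions $1_{\Si_{A_t}}$ also holds between the numbers $\mu^\ell(A_t)$. So $\mu^\ell$ extends to a finitely additive $\ZZ_\ell$-valued function on constructible sets.
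\end{Emp}

\begin{Emp}\label{E:models}
{\bf Existence of models.}
We use the following result \cite[Prop. 2.3]{Va3}. Let $\ov\Gm\to\ov S\times\ov S$ be a correspondence of irreducible schemes of the same dimension whose second projection is dominant. Then every dense open $S\subset\ov S$ contains a dense open $S'$, and there is a blow-up $\widetilde S\to\ov S$, an isomorphism over $S'$, such that $\widetilde S\sm S'$ is locally invariant for every correspondence on $\widetilde S$ which lifts the given one.

Apply this to a cell $A$. By de Jong's theorem, the normalization of $\widetilde S$ in the function field of $Y$ has a smooth alteration $V$, on which the complement of the preimage of $S'$ is a strict normal crossings divisor. Preimages of locally invariant subsets are locally invariant \cite[Lem. 1.3]{Va3}. So $V$ is a model of the cell $A'=A\cap C^{Y|_{S'}}$.

The constructible set $\Si_A\sm\Si_{A'}$ lies over $S\sm S'$. The first assertion of b) follows by induction on $\dim S$.
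\end{Emp}

\begin{Emp}\label{E:proofb}
{\bf Proof of b).}
We prove \eqref{Eq:measure} for $\mu^\ell$. Take $\La=\ZZ/\ell^r$. The cycle class of $g^![A]$ is a $c_V|_{V^0}$-morphism of the constant sheaf. Let $w^0\in H(c_V|_{V^0})$ be its class, and let $w\in H(c_V)$ be the extension of $w^0$ which vanishes on $D$.

\emph{Step 1. We have $\varphi_*w^0=eN\langle A\rangle$ in $H(c|_S)$.}
Under \eqref{Eq:PY}, the cycle class of $A$ is $e\cdot1_A$. Pull-back along $g$ gives a map
\[
g^*:P_Y\to(\varphi\times\varphi)_*\La(d)[2d],
\]
which takes the cycle class of $A$ to the push-forward of the cycle class of $g^![A]$. So it suffices to show that the composition of $g^*$ with
\[
(\varphi\times\varphi)_*\La(d)[2d]\to\Dt_*\varphi_*K_{V^0}\to\Dt_*K_S
\]
is $N$ times the map of \ref{E:cellclass}. This holds because $g$ maps the diagonal of $V^0$ to the identity section, and the composition $K_S\to\varphi_*K_{V^0}\to K_S$ of pull-back and trace is multiplication by $N$.

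\emph{Step 2. We have $\varphi_*w=eN\,j_!\ext_S\langle A\rangle$ in $H(c)$.}
Put $X'=U\sm(\ov S\sm S)$, and let $i:S\to X'$ be the closed embedding. We have $\varphi^{-1}(X')=V^0$. By \ref{E:vanish} b), $\varphi_*w$ vanishes on $X\sm X'$, and in particular on $X\sm U$. Its restriction to $X'$ is $i_*\varphi_*w^0$. By the uniqueness in Theorem \ref{T:split} a), its restriction to $U$ is $\ext_S(\varphi_*w^0)$, and $\varphi_*w$ is obtained from this restriction by $j_!$. Now use Step 1.

\emph{Step 3.}
Choose an integer $M>0$ such that \eqref{Eq:cycle}, multiplied by $M$, has integer coefficients and holds in $CH_d(C_V^0)$. The two classes
\[
M\,w|_{C_V^+}\qquad\text{and}\qquad\sum_sMr_s\,h_{s*}[u_{b_s}]
\]
vanish on $D$, by \ref{E:vanish}, and have the same restriction to $V^0$. By Theorem \ref{T:split} a) they are equal. Take their local terms at the preimage of $\beta$. Using Step 2, \ref{E:H} b), c) and Theorem \ref{T:index}, we get
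\[
MeN\,\mu^\ell(A)\equiv\sum_sMr_s\Ind_{\beta_s}(b_s)\pmod{\ell^r}.
\]
As $r$ is arbitrary, \eqref{Eq:measure} holds for $\mu^\ell$.

The right-hand side of \eqref{Eq:measure} is a rational number which does not depend on $\ell$. By \ref{E:models}, all the functions $\mu^\ell$ therefore coincide with a single $\QQ$-valued function $\mu_\beta$. Its values lie in $\ZZ_\ell$ for every $\ell\neq p$, hence in $\ZZ[1/p]$.
\end{Emp}

\begin{Emp}
{\bf Proof of a).}
Let $\La$ be finite. By \ref{E:vanish} c) we have $[u]=j_![u|_U]$, so $LT_\beta(u)=\lambda([u|_U])$. Proposition \ref{P:decomp} for $T=U$ and \ref{E:rings} now give
\[
LT_\beta(u)=\sum_A\tau_u(A)\,\mu_\beta(\Si_A),
\]
which is \eqref{Eq:main}.

If $\La$ is a ring of integers, both sides of \eqref{Eq:main} are the limits of their reductions modulo $\ell^r$. If $\La$ is a finite extension of $\QQ_\ell$, choose an integral model of $\F$ which vanishes outside $U$. A multiple of $u$ by a power of $\ell$ is defined on this model, and both sides are linear in $u$.
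\end{Emp}

\begin{Emp}
{\bf Proof of c).}
If $X\sm U$ is invariant, then $c_1^{-1}(U)=C_U$, so every $c|_U$-morphism extends to the extension by zero of its sheaf. Let $\nu$ be the difference of two measures satisfying a). Then $\int\tau_u\,d\nu=0$ for every $c|_U$-morphism $u$. We work with $c|_U$, and show by induction on $\dim S$ that $\nu(\Si_A)=0$ for every cell $A$.

Take $\La=\ZZ/\ell^r$. Let $\F$ be the direct image on $U$ of the constant sheaf on the normalization in $Y$ of the closure of $S$. The image $\Gm\subset C_S$ of $A$ is open in $c_2^{-1}(S)$, by condition (i). For a small dense open $S'\subset S$, the set $\Gm\cap c_2^{-1}(S')$ is also closed in $c_2^{-1}(S')$. Define a map $(c_{2!}c_1^*\F)|_{S'}\to\F|_{S'}$ by $u_A$ on this set and by zero on its complement.

By normality, $\F$ is the non-derived direct image of $\F|_{S'}$. Since $c_{2!}c_1^*\F$ is a sheaf, our map extends to a $c|_U$-morphism $u$. The function $\tau_u-|G|\cdot1_{\Si_A}$ is supported over $\ov S\sm S'$, so its integral against $\nu$ vanishes by induction. Thus $|G|\,\nu(\Si_A)\equiv0\pmod{\ell^r}$ for all $r$, and $\nu(\Si_A)=0$.
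\end{Emp}

\subsection{Proof of the corollaries}

\begin{Emp}
{\bf Proof of Corollary \ref{C:global}.}
By \cite[Lem. 2.3.5 and the proof of Thm. 1.2.2 b)]{Va1} (see also \cite[Lem. 1.5.4]{Va2}), there is a correspondence $\ov c:\ov C\to\ov X\times\ov X$ of proper schemes with the following properties. The scheme $X$ is open in $\ov X$, the set $\ov X\sm U$ is locally invariant, and $\ov c|_U=c|_U$. Moreover, every $u$ gives a $\ov c$-morphism $\ov u$ of the extension by zero of $\F$, with $\ov u|_U=u|_U$ and $\Tr(R\Gm_c(\ov u))=\Tr(R\Gm_c(u))$.

By the Lefschetz--Verdier formula, this trace equals $LT_\beta(\ov u)$ for $\beta=\Fix(\ov c)$. So we can take $\mu=\mu_\beta$.
\end{Emp}

\begin{Emp}
{\bf Proof of Corollary \ref{C:frob}.}
a) Represent $\F$ and $\F'$ by bounded complexes of flat constructible sheaves defined over $\fq$, and choose a partition of $U$ adapted to these complexes. For sufficiently divisible $n$, all charts, the actions of their groups and the trivializations are defined over $\mathbb F_{q^n}$. Then the isomorphism $\F_{\Fr^n(s)}\cong\F_s$ is inverse to the one induced by $\Fr^n:Y_s\to Y_{\Fr^n(s)}$, and similarly for $\F'$.

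For a cell $A$, choose an irreducible component $\widetilde A$ of $A\times_{Y^{(2)}}(Y\times Y)$. Both projections $\widetilde A\to Y$ are dominant. By Hrushovski's theorem (\cite{Hr}, \cite[Thm. 0.1]{Va3}), the image of $\widetilde A$ meets the graph of $\Fr^n$ for all large $n$. This gives a closed point $y_A\in\Fix(c^{(n)}|_U)$ such that the bijection $\Fr^n:Y_{c_1(y_A)}\to Y_{c_2(y_A)}$ is a point of $A$. By the proof of Lemma \ref{L:lisse}, we have $\Tr(u^{(n)}_{y_A})=\tau_u(A)$. So we can take the points $y_A$ and the numbers $\mu_\beta(\Si_A)$.

b) For finite $\La$ this follows from a). In general, choose integral models over $\fq$, multiply $u$ and $u'$ by the same power of $\ell$, and reduce modulo $\ell^r$.
\end{Emp}

\section{Splitting of the trace group}\label{S:split}

Here we prove Theorem \ref{T:split}, and keep its notation.

\subsection{The boundary term}

Put $\N=\Theta_Z(j\times j)_*\K_U$.

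\begin{Lem}\label{L:support}
For a closed embedding $a:T\to X$, the complex $(a\times1)^!\N$ is supported on $T\times(T\cap Z)$. It is zero if $T\subset Z$.
\end{Lem}

\begin{proof}
For $P\in\PP(X\times X)$, the base change morphism
\[
\Theta_Z(a\times1)^!P\to(a\times1)^!\Theta_ZP
\]
is an isomorphism. Indeed, both sides commute with direct sums, and for $P=\F\pp\F'$ the K\"unneth formula identifies both with $a^!\F\pp i_*i^*\F'$.

Take $P=(j\times j)_*\K_U$. By base change and Lemma \ref{L:K}, the complex $(a\times1)^!P$ is the direct image of $\K_{T\cap U}$. So it is supported on $T\times T$, and is zero if $T\subset Z$. Applying $\Theta_Z$, we get the assertion.
\end{proof}

\begin{Prop}\label{P:zero}
We have $c^!\N=0$.
\end{Prop}

\begin{proof}
For a reduced closed subscheme $B\subset C$, let $\N_B$ be the $!$-pull-back of $\N$ to $B$. Suppose that $c^!\N\neq0$, and choose a minimal $B$ with $\N_B\neq0$. Let $y$ be a generic point of $B$, and let $a:T\to X$ be the closure of $c_1(y)$. Near $y$, the map $B\to X\times X$ factors through $T\times X$.

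If $c_1(y)\in Z$, then $T\subset Z$. Otherwise $c_2(y)\notin T\cap Z$, because $Z$ is weakly invariant. In both cases, Lemma \ref{L:support} shows that $(a\times1)^!\N$ vanishes near $c(y)$. Hence $\N_B$ is supported on a smaller closed subset $B'$. It is then the direct image of $\N_{B'}$, which contradicts the minimality of $B$.
\end{proof}

\subsection{Proof of Theorem \ref{T:split}}

\begin{Emp}
{\bf Proof of a) and b).}
By Lemma \ref{L:K} we have
\[
(1\times j)_*(1\times j)^*\K_X=(j\times j)_*\K_U,\qquad
(1\times i)_*(1\times i)^!\K_X=(i\times i)_*\K_Z.
\]
Put $\K_!=(1\times j)_!(1\times j)^*\K_X$. The decomposition of $X\times X$ into $X\times U$ and $X\times Z$ gives distinguished triangles
\begin{gather}
\K_!\to\K_X\to\Theta_Z\K_X,\label{Eq:t1}\\
\K_!\to(j\times j)_*\K_U\to\N,\label{Eq:t2}\\
(i\times i)_*\K_Z\to\Theta_Z\K_X\to\N.\label{Eq:t3}
\end{gather}
The last one is obtained by applying $\Theta_Z$ to $(i\times i)_*\K_Z\to\K_X\to(j\times j)_*\K_U$.

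Apply $\Hom(c_!\La,\cdot)$. It takes $(j\times j)_*\K_U$ to $H(c|_U)$ and $(i\times i)_*\K_Z$ to $H(c|_Z)$. By Proposition \ref{P:zero}, it kills all shifts of $\N$.

By \eqref{Eq:t1}, the classes which vanish on $Z$ form the image of $\Hom(c_!\La,\K_!)$. By \eqref{Eq:t2}, the composition $\Hom(c_!\La,\K_!)\to H(c)\to H(c|_U)$ is bijective. This proves a).

By \eqref{Eq:t3}, the composition $H(c|_Z)\overset{i_*}{\to}H(c)\to\Hom(c_!\La,\Theta_Z\K_X)$ is bijective. This gives the existence and uniqueness of $i^*w$. The class $w-i_*i^*w$ vanishes on $Z$ and restricts to $w|_U$, so it equals $j_!(w|_U)$.
\end{Emp}

\begin{Emp}
{\bf Proof of c).}
Put $\G=i_*i^*\F$, and let $v:c_{2!}c_1^*\G\to\G$ be the push-forward of $u|_Z$. Since $\DD\G\pp\G=(i\times i)_*(\DD i^*\F\pp i^*\F)$, compatibly with the evaluation maps, we have $[v]=i_*[u|_Z]$.

By the definition of $u|_Z$, the map $\F\to\G$ intertwines $u$ and $v$. This means that $u$ and $v$ have the same image in $\Hom(c_!\La,\DD\F\pp\G)$.

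The maps $\varepsilon_\F$ and $\varepsilon_\G$ induce the same map $\DD\G\pp\F\to\K_X$, because this holds for the evaluation maps. Apply $\Theta_Z$, which replaces $\F$ by $\G$ in the second factor. We find that $\Theta_Z\varepsilon_\G$ is the composition
\[
\DD\G\pp\G\to\DD\F\pp\G\overset{\Theta_Z\varepsilon_\F}{\longrightarrow}\Theta_Z\K_X .
\]
Hence $[u]-[v]$ vanishes on $Z$, which means that $i^*[u]=[u|_Z]$.
\end{Emp}

\section{Local terms for logarithmic correspondences}\label{S:index}

It remains to prove Theorem \ref{T:index}. We use the additivity of traces (\cite[4.13]{Il1}, \cite[\S5]{Va2}): if a $b$-morphism lifts to the filtered derived category, then its local term is the sum of the local terms of its graded pieces.

\subsection{Filtrations}

\begin{Emp}
{\bf Two resolutions.}
Fix total orders on $I$ and $I'$. Put $\cA^n=\bigoplus_{|J|=n}\La_{D_J}$, with the \v Cech differential. The stalk of $\cA^\bullet$ at $v$ is the augmented cochain complex of the simplex with vertices $\{i\,|\,v\in D_i\}$. So $\cA^\bullet$ is a resolution of $j_!\La$. In the same way, $\cB^n=\bigoplus_{|J'|=n}\La_{E_{J'}}$ defines a resolution of $j'_!\La$, where $j':W^0\to W$ is the inclusion. We equip both complexes with their stupid filtrations.

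The morphism $u_b$ is the composition
\[
b_1^*j_!\La\overset{\alpha}{\longrightarrow}j'_!\La\overset{\theta}{\longrightarrow}b_2^!j_!\La,
\]
where $\alpha$ is the canonical isomorphism and $\theta$ is given by $[W^0]$. We lift each of the two maps.
\end{Emp}

\begin{Emp}\label{E:alpha}
{\bf The map $\alpha$.}
For $z\in W$, the map $\iota$ sends $\{a\,|\,z\in E_a\}$ to $\{i\,|\,b_1(z)\in D_i\}$. Pull-back of cochains therefore defines a map of complexes $b_1^*\cA^\bullet\to\cB^\bullet$. It is the identity over $W^0$, so it represents $\alpha$.

Its component $b_1^*\La_{D_J}\to\La_{E_{J'}}$ is zero unless $\iota$ maps $J'$ bijectively onto $J$. In that case it is the restriction map times the sign of this bijection.
\end{Emp}

\begin{Emp}\label{E:theta}
{\bf The map $\theta$.}
Up to the twist $(d)[2d]$, the dual of $\theta$ is the pull-back map $b_2^*j_*\La\to j'_*\La$.

By purity, $\DD(\cA^n[-n])=\cA^n(d-n)[2d-n]$ is a sheaf placed in degree $n-2d$. Hence the dual of the stupid filtration of $\cA^\bullet$ is the canonical filtration of $j_*\La(d)[2d]$, and similarly for $\cB^\bullet$. The functor $b_2^*$ is exact, and every morphism of complexes respects canonical filtrations. So $\theta$ lifts to the filtered derived category. Its graded pieces are dual to the pull-back maps $b_2^*R^nj_*\La\to R^nj'_*\La$.

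The Kummer classes of local equations of the $D_i$, and their cup products, identify $R^nj_*\La$ with $\cA^n(-n)$. This agrees with the identification given by duality up to a unit which depends only on $n$ and $d$. Indeed, on the summand indexed by $J$ both identifications can be computed for the divisor $\bigcup_{i\in J}D_i$, and \'etale locally this is the union of $n$ coordinate hyperplanes in $\mathbb A^d$. The same unit occurs on $W$, so it cancels.

A local equation of $D_i$ pulls back to a unit times the product of the $m_{a,i}$-th powers of local equations of the $E_a$. So the pull-back on $R^1$ has matrix $(m_{a,i})$, and the pull-back on $R^n$ is given by its minors of size $n$.

Dualizing, we find that the component $\La_{E_{J'}}\to b_2^!\La_{D_J}$ of the graded piece of $\theta$ is $\det(m_{a,i})_{a\in J',\,i\in J}$ times the map given by the cycle $[E_{J'}]$. Note that $b_2(E_{J'})\subset D_J$ whenever this minor is non-zero.
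\end{Emp}

\subsection{Proof of Theorem \ref{T:index}}

By \ref{E:alpha} and \ref{E:theta}, the morphism $u_b$ lifts to the filtered derived category. Its $n$-th graded piece is a $b$-morphism of $\bigoplus_{|J|=n}\La_{D_J}[-n]$. The local term of this piece is $(-1)^n$ times the sum of the local terms of its diagonal entries.

The sign in \ref{E:alpha} times the minor in \ref{E:theta} equals $\delta(J')$. So the diagonal entry indexed by $J$ is
\[
\sum_{J'}\delta(J')\,u_{J'},
\]
where $J'$ runs over the subsets with $\iota(J')=J$ and $\delta(J')\neq0$. Here $u_{J'}$ is the push-forward, along closed embeddings, of the morphism of the constant sheaf given by the cycle $[E_{J'}]$ on the correspondence $E_{J'}\to D_J\times D_J$.

Local terms commute with proper push-forwards \cite[Prop. 2.2.4]{Va1}. For the constant sheaf on the smooth scheme $D_J$, the evaluation map is restriction to the diagonal. Since cycle classes commute with refined pull-backs, we get $LT_\beta(u_{J'})=(E_{J'}\cdot\Dt)_\beta$. Summing over $J$, we obtain \eqref{Eq:index}. This proves Theorem \ref{T:index}, the last ingredient of Theorem \ref{T:main}.

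\end{document}
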